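\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gr}{\mathrm{gr}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\title{Stationary phase, degenerate critical points, and Hodge theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp converse to the stationary phase theorem. If a smooth real function of $n$ variables has a degenerate critical point, then for some amplitude its oscillatory integral is not $o(\lambda^{-n/2+1/6})$. Thus Arnold's singularity index is $0$ at a Morse point and at least $1/6$ at every other critical point. This strengthens Jeddi's solution of a conjecture of Palamodov, and requires neither analyticity nor isolatedness. We also show that any index below $1/2$ equals $1/2-1/h$ for an integer $h$. In that case the phase satisfies a {\L}ojasiewicz inequality, and its integrals have complete asymptotic expansions without logarithms. The proofs use the Hodge filtration on the vanishing cohomology of an auxiliary complex singularity, for which $\R^n$ is a Lefschetz thimble.
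\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a real $C^\infty$ function near $0\in\R^n$ with $f(0)=0$ and $df(0)=0$. For a smooth amplitude $\varphi$ supported near the origin, consider
\[ I_f(\varphi;\lambda)=\int_{\R^n}e^{i\lambda f(x)}\varphi(x)\,dx,\qquad \lambda\to+\infty. \]
Call $\gamma$ a \emph{decay rate} of $f$ if there is a neighborhood $U$ of $0$ such that $I_f(\varphi;\lambda)=O(\lambda^{-\gamma})$ for all $\varphi\in C_c^\infty(U)$. Arnold's \emph{singularity index} \cite{Arn73} is
\[ \beta(f)=\frac n2-\sup\{\gamma\mid \gamma\text{ is a decay rate of }f\}. \]
By the stationary phase theorem, $\beta(f)=0$ if the critical point is nondegenerate.

In this paper we prove the converse for all smooth phases (Theorem \ref{thm:A}). We also determine the values of $\beta$ below $1/2$ and the form of the asymptotics in that range (Theorem \ref{thm:B}). Both results are deduced from a statement about complex polynomials (Theorem \ref{thm:C}), which we prove by Hodge theory.

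\subsection{The converse of stationary phase}
One expects a degenerate critical point to contribute more than a nondegenerate one, since the phase is nearly constant on a larger set. This is the usual explanation of the brightness of caustics \cite{Dui74}. However, the term predicted by such a volume count can cancel for every amplitude; see Example \ref{ex:cubic} and \cite{DNS05,KS25}. Our first result limits this cancellation.

\begin{thm}\label{thm:A}
If the critical point of $f$ at $0$ is degenerate, then every neighborhood of $0$ supports an amplitude $\varphi$ with
\[ \limsup_{\lambda\to\infty}\ \lambda^{\frac n2-\frac16}\,|I_f(\varphi;\lambda)|>0. \]
In particular, $\beta(f)=0$ if and only if the critical point is nondegenerate, and $\beta(f)\geq 1/6$ otherwise.
\end{thm}

\noindent The Airy phase $x_1^3+x_2^2+\dots+x_n^2$ shows that $1/6$ is optimal.

The index is known in several cases where the leading term is governed by the volume of sublevel sets. These include analytic phases in two variables and Newton nondegenerate phases of Newton distance greater than $1$ \cite{Var76}, and smooth phases of finite type in two variables \cite{IM11}. In general it is not even obvious that $\beta(f)>-\infty$. For analytic $f$ this was conjectured by Palamodov \cite{Pal86} and proved by Jeddi \cite{Jed02}. Building on Malgrange \cite{Mal74}, he showed that a cycle determined by $\R^n$ is nonzero in the homology of the Milnor fiber. Barlet \cite{Bar04} showed that the monodromy of this cycle determines the exponents modulo $\Z$. To our knowledge, Theorem \ref{thm:A} does not appear in the literature even for polynomials.

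\subsection{Small values of the index}
Arnold \cite{Arn73} found that a simple singularity with Coxeter number $h$ has index $1/2-1/h$. No other value below $1/2$ occurs, even among smooth phases. For an integer $h\geq2$, let $\Theta_h$ be the set of positive rational numbers whose denominator in lowest terms lies between $2$ and $h$.

\begin{thm}\label{thm:B}
Suppose that $\beta(f)<1/2$. Then the following hold.
\begin{enumerate}
\item There are $c,L>0$ such that $|\nabla f(x)|\geq c|x|^L$ near $0$. In particular, the critical point is isolated.
\item We have $\beta(f)=1/2-1/h$ for an integer $h\geq 2$, and $h=2$ if and only if the critical point is nondegenerate.
\item For every $\varphi$ supported close enough to $0$ there is an asymptotic expansion
\[ I_f(\varphi;\lambda)\sim\lambda^{-\frac{n-1}2}\sum_{\theta\in\Theta_h}c_\theta(\varphi)\lambda^{-\theta}. \]
Every neighborhood of $0$ supports an amplitude with $c_{1/h}(\varphi)\neq0$.
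\end{enumerate}
\end{thm}

Every $h$ occurs, and the threshold $1/2$ is optimal (Example \ref{ex:flat}). We do not know whether $\beta(f)<1/2$ forces the critical point to be simple.

\subsection{Complex phases and vanishing cycles}
A smooth phase has no complexification. Instead, we move a factor $e^{-\lambda q}$ from the amplitude into the phase, where $q$ is a positive form of high degree, and replace $f$ by a Taylor polynomial. This leads to the following class.

We call $\Phi\in\C[x_1,\dots,x_n]$ \emph{admissible} if $\Phi(0)=0$, the origin is an isolated critical point of $\Phi$ in $\C^n$, and on $\R^n$ we have $\Re\Phi=\sum_j\tau_jx_j^{2R_j}$ with $\tau_j>0$ and integers $R_j\geq1$. For a polynomial $P$, the integral
\[ J_\Phi(P;\lambda)=\int_{\R^n}e^{-\lambda\Phi}P\,dx \]
has an asymptotic expansion in the functions $\lambda^{-\alpha}(\log\lambda)^j$. Let $\alpha(\Phi)$ be the least $\alpha$ that occurs for some $P$, or $\infty$ if none does.

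\begin{thm}\label{thm:C}
Let $\Phi$ be admissible. Then $\alpha(\Phi)\leq n/2$. If $\alpha(\Phi)>(n-1)/2$, then
\[ \alpha(\Phi)=\frac{n-1}2+\frac1h \]
for an integer $h\geq2$, no logarithms occur, and all exponents lie in $(n-1)/2+\Theta_h$. In this case $h=2$ if and only if the Hessian of $\Phi$ at $0$ is nondegenerate.
\end{thm}

The proof has two ingredients. First, a real homology class that annihilates a piece of the Hodge filtration also annihilates its complex conjugate, so its periods cannot all be small (Proposition \ref{prop:hodge}). Second, the class defined by $\R^n$ belongs to a distinguished basis of vanishing cycles (Proposition \ref{prop:thimble}). This allows us to treat the case of equality.

\subsection{Consequences and examples}
Writing a hypersurface as a graph over its tangent plane gives the following. Decay is assumed along one ray only.

\begin{corollary}
Let $S\subset\R^{n+1}$ be a smooth hypersurface with surface measure $d\sigma$, and let $\nu$ be a unit normal at $x\in S$. The Gaussian curvature at $x$ is nonzero if and only if $\widehat{\varphi\,d\sigma}(\lambda\nu)=o(\lambda^{-n/2+1/6})$ for all smooth $\varphi$ supported close enough to $x$.
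\end{corollary}

\begin{example}\label{ex:cubic}
Let $f=x^3-x|y|^2$ on $\R\times\R^5$. The critical point is isolated, and homogeneity predicts a leading term of order $\lambda^{-2}$. Take an amplitude equal to $x^j$ near $0$ and integrate out $y$. The coefficient of $\lambda^{-2-j/3}$ is then a nonzero multiple of
\[ \int_\R(x-i0)^{s-1}e^{ix^3}dx=\tfrac13\Gamma(s/3)\bigl(e^{i\pi s/6}-e^{-7i\pi s/6}\bigr),\qquad s=j-\tfrac32. \]
This vanishes for $j=0$ but not for $j=1$. So $\beta(f)=2/3$ rather than $1$.
\end{example}

\begin{example}\label{ex:flat}
The phase $x_1^h+x_2^2+\dots+x_n^2$ has index $1/2-1/h$. For $f=e^{-1/x_1^2}+x_2^2+\dots+x_n^2$ and $\varphi(0)\neq0$, the integral has size $\lambda^{-(n-1)/2}(\log\lambda)^{-1/2}$. Here $\beta(f)=1/2$, and all three conclusions of Theorem \ref{thm:B} fail.
\end{example}

\subsection*{Outline of the paper}
In \S\ref{sec:hodge} we study integral cycles with small periods. In \S\ref{sec:real} we identify the real cycle and prove Theorem \ref{thm:C}. In \S\ref{sec:arcs} we prove a uniformity statement needed for phases that are flat along a curve. Theorems \ref{thm:A} and \ref{thm:B} are proved in \S\ref{sec:proofs}.

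\subsection*{Convention}
The notation $O(u^\infty)$ means $O(u^M)$ for every $M$ as $u\to0^+$, and similarly for $O(\lambda^{-\infty})$. Positive constants $c$ and $C$ may change from line to line.

\section{Periods and the Hodge filtration}\label{sec:hodge}

Let $\Phi\colon(\C^n,0)\to(\C,0)$, $n\geq2$, have an isolated critical point with Milnor number $\mu$. Fix a closed Milnor ball $B$ and a small disc $D=\{|t|\leq\eta\}$, and put $X_t=B\cap\Phi^{-1}(t)$. Our reference for the standard facts below is \cite{AGV88}.

\subsection{Vanishing cohomology}
Let $H=H^{n-1}(X_\eta,\C)$, with monodromy $T=T_sT_u$ and $N=\log T_u$. For $\alpha\in\Q/\Z$ let $H_\alpha=\ker(T_s-e^{-2\pi i\alpha})$, and put $H'=\bigoplus_{\alpha\neq0}H_\alpha$. Thus $H=H_0\oplus H'$.

A class $\delta\in H_{n-1}(X_\eta,\Z)$ extends to a flat family $\delta(t)$ for $0<t\leq\eta$. For a germ $\omega$ of a holomorphic $n$-form and small $t$,
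\begin{equation}\label{eq:period}
\int_{\delta(t)}\frac{\omega}{d\Phi}=\sum_{\alpha,j}\langle A_{\alpha,j}(\omega),\delta\rangle\,t^{\alpha-1}(\log t)^j.
\end{equation}
Here $\alpha$ runs over positive rational numbers with bounded denominator, $A_{\alpha,j}(\omega)\in H_\alpha$, and $A_{\alpha,j}(\omega)$ is a fixed nonzero multiple of $N^jA_{\alpha,0}(\omega)$ \cite{Mal74}. We call $\alpha$ an \emph{exponent of $\delta$} if $\langle A_{\alpha,j}(\omega),\delta\rangle\neq0$ for some $\omega$ and $j$.

\begin{thm}[\cite{Ste77,Var82,SS85}]\label{thm:mhs}
The space $H$ carries a mixed Hodge structure $(W_\bullet,F^\bullet)$, preserved by $T_s$, with the following properties.
\begin{enumerate}
\item $W_\bullet$ is the monodromy filtration of $N$, centered at $n-1$ on $H'$ and at $n$ on $H_0$.
\item $F^p$ is contained in the span of the vectors $A_{\alpha,j}(\omega)$ with $\alpha\leq n-p$.
\end{enumerate}
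\end{thm}

\subsection{Cycles with small periods}
In this subsection $n=2m+1\geq3$.

\begin{prop}\label{prop:hodge}
Let $0\neq\delta\in H_{n-1}(X_\eta,\Z)$ have no exponent $\leq m$. Then there is an integer $h\geq2$ such that $m+1/h$ is an exponent of $\delta$ and all exponents lie in $m+\Theta_h$. No logarithms occur in \eqref{eq:period}. Moreover, $h=2$ if and only if $T\delta=-\delta$.
\end{prop}

\begin{proof}
Let $E$ be the span of the $A_{\alpha,j}(\omega)$ with $\alpha\leq m$, and put $K=E+\overline E$. This space is stable under $T_s$ and $N$. It contains $F^{m+1}+\overline{F^{m+1}}$ by Theorem \ref{thm:mhs}. The class $\delta$ annihilates $E$ and is real, so it annihilates $K$.

A Hodge structure of weight $w\geq2m+1$ is the sum of $F^{m+1}$ and $\overline{F^{m+1}}$. Hence, on each of $H_0$ and $H'$,
\begin{equation}\label{eq:W}
W_w=(K\cap W_w)+W_{w-1}
\end{equation}
for $w\geq2m+1$. Let $w_0\in\{2m,2m+1\}$ be the center of the filtration. For $w<w_0$, the map $N^{w_0-w}\colon\gr^W_{2w_0-w}\to\gr^W_w$ is onto, and $2w_0-w\geq2m+1$. Since $NK\subseteq K$, \eqref{eq:W} holds for $w<w_0$ as well. So it holds for all $w$ on $H_0$, and for all $w\neq2m$ on $H'$. Therefore
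\[ H_0\subseteq K,\qquad W_{2m-1}H'\subseteq K,\qquad H'\subseteq K+W_{2m}H'. \]
It follows that $NH\subseteq K$. Since $\gr^W_{2m}=F^m+\overline{F^{m+1}}$, it also follows that $H=K+F^m$.

As $\delta$ annihilates $NH$, there are no logarithms in \eqref{eq:period}. Let $Z\subset\Q/\Z$ be the set of $\alpha$ such that $\delta$ is nonzero on $H_\alpha$. It is nonempty and does not contain $0$. Let $h\geq2$ be the largest order of an element of $Z$. Then every exponent lies in $m+\Theta_h$, and $h=2$ exactly when $T\delta=-\delta$.

Since $T$ and $\delta$ are defined over $\Q$, Galois conjugation shows that $1/h\in Z$. From $H=K+F^m$ we see that $\delta$ is nonzero on $F^mH_{1/h}$. By Theorem \ref{thm:mhs}, $\delta$ has an exponent $\alpha\leq m+1$ with $\alpha\equiv1/h \bmod \Z$. As $\alpha>m$, we get $\alpha=m+1/h$.
\end{proof}

\begin{lemma}\label{lem:dynkin}
Let $\delta$ belong to a distinguished basis of vanishing cycles. Then $T\delta=-\delta$ if and only if $\mu=1$.
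\end{lemma}

\begin{proof}
Let the basis be $\delta_1,\dots,\delta_\mu$, with $\delta=\delta_l$. Since $n$ is odd, the Picard--Lefschetz formula gives $T=s_1\cdots s_\mu$, where $s_j(x)=x-(x,\delta_j)\delta_j$ and the intersection form is normalized by $(\delta_j,\delta_j)=2$. If $\mu=1$, then $T=-1$.

Conversely, if $T\delta_l=-\delta_l$, then
\[ s_{l+1}\cdots s_\mu\,\delta_l=-s_ls_{l-1}\cdots s_1\,\delta_l. \]
The left side lies in the span of the $\delta_j$ with $j\geq l$, and the right side in the span of those with $j\leq l$. So both are multiples of $\delta_l$. Reading off the coefficients of $\delta_\mu,\delta_{\mu-1},\dots$ on the left and of $\delta_1,\delta_2,\dots$ on the right, we find successively that $(\delta_l,\delta_j)=0$ for all $j\neq l$. The Dynkin diagram of a distinguished basis is connected \cite{Gab74,Laz73}, so $\mu=1$.
\end{proof}

\section{The real cycle}\label{sec:real}

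Let $\Phi$ be admissible, with $n\geq2$. Choose a small closed real ball $B_\R$ about $0$, inside $B$, on which $|\Phi|<\eta/2$. Choose $b>0$ with $\Re\Phi\geq2b$ on $\partial B_\R$. Then $\partial B_\R$ is a cycle lying over the contractible set $\{t\in D\mid\Re t\geq b\}$, so it defines a class $\delta_\R\in H_{n-1}(X_\eta,\Z)$. By Stokes' theorem (see \cite{Mal74} or \cite[Chapter 11]{AGV88}),
\begin{equation}\label{eq:laplace}
\int_{B_\R}e^{-\lambda\Phi}\omega=\int_0^be^{-\lambda t}\Bigl(\int_{\delta_\R(t)}\frac\omega{d\Phi}\Bigr)dt+O(e^{-b\lambda}).
\end{equation}
For $\omega=P\,dx$, the left side differs from $J_\Phi(P;\lambda)$ by an exponentially small term. A form vanishing to order $l$ at $0$ contributes $O(\lambda^{-l/2R})$, where $R=\max R_j$, so polynomial forms detect every term of \eqref{eq:period}. Hence the exponents and powers of the logarithm that occur in the $J_\Phi(P;\lambda)$ are those of $\delta_\R$.

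\begin{prop}\label{prop:thimble}
The class $\delta_\R$ belongs to a distinguished basis of vanishing cycles.
\end{prop}

We will perturb $\Phi$ so that the origin becomes a Morse point. A priori, $B_\R$ is then the thimble of the origin plus thimbles of other critical values in the right half-plane. We exclude the latter because they turn faster than the perturbation parameter.

\subsection{A Morsification}
Let $V$ be the space of complex polynomials spanned by the monomials of degrees $2$ and $3$. For $x\neq0$ the map $V\ni Q\mapsto dQ(x)$ is onto. By Sard's theorem, for generic small $Q$ the $\mu$ critical points of $\Phi+Q$ in $B$ are nondegenerate. The differential of a critical value with respect to $Q$ is evaluation at the critical point, and $V$ separates points. So the critical values are generically distinct, and their discriminant is a nonzero holomorphic germ on $(V,0)$.

Choose a real $Q\in V$ with positive definite quadratic part, at which the lowest homogeneous part of this germ is nonzero. Shrinking $B_\R$, we may assume that $Q\geq c|x|^2$ on $B_\R$.

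For small $\varepsilon\neq0$, the function $\Phi_\varepsilon=\Phi+\varepsilon Q$ has nondegenerate critical points $x_0=0,x_1,\dots,x_{\mu-1}$ with distinct critical values $v_0=0,v_1,\dots,v_{\mu-1}$. On the half-plane $\Re\varepsilon>0$ we have Puiseux expansions
\[ v_j(\varepsilon)=c_j\varepsilon^{k_j}(1+o(1)),\qquad c_j\neq0\quad(j\geq1). \]
Since $v_j'(\varepsilon)=Q(x_j(\varepsilon))\to0$, we have $k_j>1$.

For $\theta,s\in\R$ put
\[ Y_\varepsilon=B\cap\Phi_\varepsilon^{-1}(D),\qquad Y_{\varepsilon,\theta}^s=\{x\in Y_\varepsilon\mid\Re(e^{-i\theta}\Phi_\varepsilon(x))\geq s\}. \]
For small $|\varepsilon|$, the groups $H_n(Y_\varepsilon,Y^b_{\varepsilon,\theta})$ form a local system in $(\varepsilon,\theta)$. The boundary map identifies them with the homology of the Milnor fiber. Let $\Gamma$ be the flat section corresponding to $\delta_\R$. For $\theta=0$ and all small $\varepsilon$ it is represented by $B_\R$. Define
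\[ \ell(\varepsilon,\theta)=\sup\bigl\{s<b\ \big|\ \Gamma\text{ comes from }H_n(Y^s_{\varepsilon,\theta},Y^b_{\varepsilon,\theta})\bigr\}. \]

We claim that
\begin{equation}\label{eq:zero}
\ell(\varepsilon,0)=0\qquad\text{if }\Re\varepsilon>0.
\end{equation}
Indeed, $\Re\Phi_\varepsilon\geq c(\Re\varepsilon)|x|^2$ on $B_\R$, so $\ell\geq0$. If $\ell>0$, then $\int_{B_\R}e^{-\lambda\Phi_\varepsilon}dx$ would be exponentially small by Stokes' theorem. But Laplace's method gives
\begin{equation}\label{eq:gauss}
\int_{B_\R}e^{-\lambda\Phi_\varepsilon}dx\sim(2\pi/\lambda)^{n/2}\bigl(\det\Phi_\varepsilon''(0)\bigr)^{-1/2}.
\end{equation}
This proves \eqref{eq:zero}, and also that $\Gamma\neq0$.

For $\varepsilon\neq0$, call $\theta'$ \emph{good} if the rays $v_j+e^{i\theta'}\R_{\geq0}$ are disjoint. This excludes finitely many directions. The thimbles $\Delta_j$ over these rays form a basis, and their boundaries, suitably ordered, form a distinguished basis. Write $\Gamma=\sum n_j\Delta_j$.

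If $|\theta-\theta'|<\pi/2$, then $\Re(e^{-i\theta}t)$ increases along the rays. So for generic $s$, the image of $H_n(Y^s_{\varepsilon,\theta},Y^b_{\varepsilon,\theta})$ is spanned by the $\Delta_j$ with $\Re(e^{-i\theta}v_j)>s$. Consequently
\begin{equation}\label{eq:min}
\ell(\varepsilon,\theta)=\min_{n_j\neq0}\Re\bigl(e^{-i\theta}v_j(\varepsilon)\bigr)\qquad\text{for }|\theta-\theta'|<\pi/2.
\end{equation}
The $n_j$ are locally constant in $\varepsilon$ while $\theta'$ remains good. Hence $\ell$ is continuous for $\varepsilon\neq0$.

\subsection{Identification of the cycle}

\begin{proof}[Proof of Proposition \ref{prop:thimble}]
Fix $k_*>1$ with $k_*\leq k_j$ for all $j\geq1$. Put
\[ \Omega=\{(\xi,\theta)\in\R^2\mid|\xi|+|\theta|/k_*<\pi/2\},\qquad\ell_\rho(\xi,\theta)=\ell(\rho e^{i\xi},\theta). \]
We claim that on each compact subset of $\Omega$ we have $\ell_\rho=0$ for all small $\rho>0$.

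Apply \eqref{eq:min} with a good $\theta'$ close to $\theta$. For every $(\rho,\xi,\theta)$ we can then choose an index $j=j(\rho,\xi,\theta)$ such that
\begin{equation}\label{eq:support}
\ell_\rho(\xi,\theta+\tau)\leq\Re\bigl(e^{-i(\theta+\tau)}v_j(\rho e^{i\xi})\bigr)\quad\text{for }|\tau|\leq1,\text{ with equality at }\tau=0.
\end{equation}
Call $j\geq1$ \emph{active} if $j=j(\rho_\nu,\xi_\nu,\theta_\nu)$ along a sequence with $\rho_\nu\to0$ and $(\xi_\nu,\theta_\nu)$ converging in $\Omega$. On a compact subset of $\Omega$, and for small $\rho$, the chosen index is always $0$ or active. So it suffices to show that no index is active.

Suppose otherwise, and take an active $j$ with $k=k_j$ minimal. Locally uniformly on $\Omega$, the number $\rho^{-k}\ell_\rho(\xi,\theta)$ is within $o(1)$ of the set
\[ \{0\}\cup\{\Re(c_le^{i(k\xi-\theta)})\mid k_l=k\}. \]
This set has at most $\mu$ elements. It is constant along the segment from $(\xi,\theta)$ to $(\xi-\theta/k,0)$, on which $|\xi|+|\theta|/k_*$ never exceeds its initial value. The function $\ell_\rho$ is continuous on this segment, and it vanishes at the endpoint by \eqref{eq:zero}. Therefore $\rho^{-k}\ell_\rho\to0$ locally uniformly on $\Omega$.

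Now divide \eqref{eq:support} by $\rho^k$ and pass to the limit along a sequence that makes $j$ active. At the limit point $(\xi,\theta)$ we obtain
\[ \Re\bigl(c_je^{i(k\xi-\theta-\tau)}\bigr)\geq0\quad\text{for all small }|\tau|, \]
with equality at $\tau=0$. This is impossible because $c_j\neq0$. The claim follows.

Since $k_*>1$, the set $\Omega$ contains $\{0\}\times[-\pi/2-\tau,\pi/2+\tau]$ for some $\tau>0$. Fix a small $\varepsilon>0$ for which $\ell$ vanishes on this segment, and a good $\theta'$ with $|\theta'|<\tau$. If $n_j\neq0$, then \eqref{eq:min} gives $\Re(e^{-i\theta}v_j)\geq0$ whenever $|\theta-\theta'|<\pi/2$. So $v_j$ lies on the ray $e^{i\theta'}\R_{\geq0}$, and $j=0$ because $\theta'$ is good. Thus $\Gamma=n_0\Delta_0$. Up to sign, the integral over $\Delta_0$ has the asymptotics \eqref{eq:gauss}, so $n_0=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
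The polynomial $\Phi(x)+y^2$ is again admissible. The integral $J_{\Phi+y^2}(Py^l;\lambda)$ vanishes for odd $l$, and is a nonzero multiple of $\lambda^{-(l+1)/2}J_\Phi(P;\lambda)$ for even $l$. So the theorem for $\Phi+y^2$ implies it for $\Phi$, and we may assume that $n=2m+1\geq3$.

If $\alpha(\Phi)\leq m$ there is nothing to prove. Otherwise Proposition \ref{prop:hodge} applies to $\delta_\R\neq0$. It gives $\alpha(\Phi)=m+1/h\leq n/2$ and the form of the expansions. By Lemma \ref{lem:dynkin} and Proposition \ref{prop:thimble}, we have $h=2$ if and only if $\mu=1$.
\end{proof}

\section{Constructible functions along smooth arcs}\label{sec:arcs}

We will apply Theorem \ref{thm:C} to polynomials that depend smoothly, but not analytically, on a parameter $u$. This section shows that the resulting lower bounds deteriorate at most like a power of $u$.

\subsection{Subanalytic functions}
``Subanalytic'' always means globally subanalytic. We use cell decomposition, definable choice, and the following facts \cite{DM96}.
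\begin{itemize}
\item A subanalytic function of $u>0$ either vanishes for small $u$ or is asymptotic to $cu^r$, with $c\neq0$ and $r\in\Q$.
\item Let $Z\subset\Sigma$ be compact subanalytic sets, and let $\phi$ be continuous and subanalytic on $\Sigma\setminus Z$. For large $L$, the extension of $\dist(\cdot,Z)^L\phi$ by zero is H\"older continuous on $\Sigma$. (The distance to the empty set is taken to be $1$.)
\end{itemize}
A function is \emph{constructible} if it is a finite sum of finite products of subanalytic functions and logarithms of positive subanalytic functions. Parameter integrals of integrable subanalytic functions are constructible \cite{CLR00,CM11}.

Let $A$ be a closed ball in a Euclidean space, and let $a\colon[0,u_1)\to A$ be smooth.

\begin{lemma}\label{lem:shadow}
There is a Borel map $u\mapsto p(u)\in A$ with $|p(u)-a(u)|=O(u^\infty)$ and the following property. For every constructible $g\colon A\to\R$, either $g(p(u))=0$ for all small $u$, or there is $C$ such that, for small $u$,
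\[ |g(p(u))|\geq u^C,\qquad|g(p(u'))-g(p(u))|\leq\tfrac12|g(p(u))|\quad\text{if }|u'-u|\leq u^C. \]
\end{lemma}

\begin{proof}
Put $\tilde a(u)=(a(u),u)$, and let $\tilde a_l$ be its Taylor polynomial of order $l$. Let $\Sigma\subseteq A\times[0,1]$ be compact and subanalytic. Each function $\dist(\tilde a_l(u),\Sigma)$ is subanalytic and differs from $\dist(\tilde a(u),\Sigma)$ by $O(u^l)$. Hence $\dist(\tilde a(u),\Sigma)$ is either $O(u^\infty)$ or bounded below by a power of $u$.

Choose $\Sigma$ of minimal dimension among the sets of the first kind. Let $\pi$ be a subanalytic map sending each point to a nearest point of $\Sigma$. Set
\[ \tilde p(u)=(p(u),w(u))=\pi(\tilde a(u)). \]

Let $\phi$ be a subanalytic function on $\Sigma$. Outside a closed subanalytic set $Z$ with $\dim Z<\dim\Sigma$, it is continuous and its sign is locally constant. By minimality, $\dist(\tilde a(u),Z)$ is bounded below by a power of $u$. Apply the H\"older property to $\phi$ and to $1/\phi$, the latter defined as $0$ where $\phi=0$. We get $C,\vartheta>0$ such that, for all $x,x'\in\Sigma$ within $u^C$ of $\tilde a(u)$,
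\begin{equation}\label{eq:holder}
|\phi(x)-\phi(x')|\leq u^{-C}|x-x'|^\vartheta,\qquad\phi(x)=0\ \text{ or }\ u^C\leq|\phi(x)|\leq u^{-C}.
\end{equation}
For large $l$, the subanalytic function $\phi(\pi(\tilde a_l(u)))$ therefore differs from $\phi(\tilde p(u))$ by $o(u^C)$. By \eqref{eq:holder}, $\phi(\tilde p(u))$ either vanishes for small $u$ or is asymptotic to $cu^r$, with $c\neq0$ and $r\in\Q$. Moreover, given $M$, it varies by at most $u^M$ on $|u'-u|\leq u^{M'}$ when $M'$ is large enough.

If $\phi>0$, write $\log\phi=r\log w+\log(\phi/w^r)$. Since $w(u)\sim u$, the quotient $\phi/w^r$ lies in $[c/2,2c]$ along $\tilde p(u)$, and the logarithm is subanalytic on this interval. So for small $u$,
\[ g(p(u))=\sum_j\phi_j(\tilde p(u))\,(\log w(u))^j \]
with finitely many subanalytic $\phi_j$. Either all terms vanish for small $u$, or one of them dominates the others. In the second case both estimates follow from the previous paragraph.
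\end{proof}

\subsection{A uniform lower bound}

\begin{prop}\label{prop:uniform}
Let $S\colon A\times(0,1)\to\R^l$ have constructible components, and let $\kappa>0$. Assume that
\begin{enumerate}
\item $|S(a,\sigma)-S(a',\sigma)|\leq C\sigma^{-C}|a-a'|$ for all $a,a'\in A$;
\item for no $a\in A$ do we have $S(a,\sigma)=o(\sigma^{-\kappa})$ as $\sigma\to0$.
\end{enumerate}
Then there is $M_0\geq2$ with the following property. For each $M\geq M_0$, all small enough $u_0$, and every probability density $\psi$ supported in $|u-u_0|\leq u_0^{M_0}$, there is $\sigma\in[u_0^M,2u_0^M]$ with
\[ \Bigl|\int\psi(u)S(a(u),\sigma)\,du\Bigr|\geq u_0^{M_0}\sigma^{-\kappa}. \]
\end{prop}

\begin{proof}
We use the preparation theorem \cite{LR97} near $\sigma=0$. It gives an integer $e\geq1$, a subanalytic $b\colon A\to(0,1)$, and a finite subanalytic partition of $A$. Over each piece, and for $\sigma<b(a)$, every subanalytic function occurring in $S$ has the form
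\[ c(a)\,\sigma^r\,U\bigl(a,(\sigma/b(a))^{1/e}\bigr). \]
Here $r\in\Q$, the functions $c$ and $U$ are subanalytic, and $U(a,y)$ is smooth in $y\in[0,1]$. Each of $U$, $1/U$ and $\partial_y^jU$ is bounded.

Expand $U$ and $\log|U|$ in $y$ to high order, and shrink $b$ to absorb the coefficients of the remainder. We obtain $\kappa'\in(0,\kappa)$ and finitely many maps $g_{r,j}$ on $A$ with constructible components, indexed by $r\geq\kappa$ and $j\geq0$, such that
\begin{equation}\label{eq:prepared}
\Bigl|S(a,\sigma)-\sum_{r,j}g_{r,j}(a)\,\sigma^{-r}(\log\sigma)^j\Bigr|\leq\sigma^{-\kappa'}\qquad\text{for }\sigma<b(a).
\end{equation}

By (2), the $g_{r,j}$ have no common zero. So some component of one of them satisfies the second alternative of Lemma \ref{lem:shadow}. The same is true of $b$. Put $\bar g_{r,j}=\int\psi(u)g_{r,j}(p(u))\,du$. For large $M_0$ we get $\max|\bar g_{r,j}|\geq u_0^C$, with $C$ independent of $M_0$ and $M$.

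Let $\sigma_0=u_0^M$ and $\sigma\in[\sigma_0,2\sigma_0]$. For large $M_0$, \eqref{eq:prepared} applies at $p(u)$ for all $u$ in the support of $\psi$. By (1), replacing $a(u)$ by $p(u)$ costs $O(u_0^\infty)$. Thus
\[ \int\psi(u)S(a(u),\sigma)\,du=\sum_{r,j}\bar g_{r,j}\,\sigma^{-r}(\log\sigma)^j+O(\sigma_0^{-\kappa'}). \]
Write $\sigma=\sigma_0s$. The functions $s^{-r}(\log s)^j$ are linearly independent on $[1,2]$. So for some $s\in[1,2]$, the sum has norm at least $c\,u_0^C\sigma_0^{-\kappa}|\log\sigma_0|^{-J}$, where $J$ is the largest $j$ that occurs. It remains to take $M_0>C+1$ with $M_0(\kappa-\kappa')>C+1$.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

We use the following remark twice. Let $p$ be a real polynomial vanishing to order at least $2$ at $0$, let $R\geq1$, and put $q=\tau\sum x_j^{2R}$. By upper semicontinuity of the Milnor number, $q-ip$ is admissible for large $\tau$. It remains so under small changes of $p$ among such polynomials of bounded degree.

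\subsection{The {\L}ojasiewicz inequality}

\begin{prop}\label{prop:loj}
If $f$ has a decay rate $\gamma>(n-1)/2$, then $|\nabla f(x)|\geq c|x|^L$ near $0$ for some $c,L>0$.
\end{prop}

\begin{proof}
We may assume that $\gamma<n$. By the Banach--Steinhaus theorem, there is $k$ such that
\begin{equation}\label{eq:BS}
|I_f(\varphi;\lambda)|\leq C\lambda^{-\gamma}\|\varphi\|_{C^k}\qquad(\lambda\geq1)
\end{equation}
for all $\varphi$ supported in a fixed small ball about $0$. Suppose that the conclusion fails.

\smallskip\noindent\emph{Step 1: a formal curve of critical points.}
Let $\mathfrak j\subset\R[[x]]$ be the ideal generated by the Taylor series of the $\partial_jf$. We use the real Nullstellensatz for formal power series \cite[Chapter IV]{Rui93}. It says that if $g$ vanishes on every real formal arc on which $\mathfrak j$ vanishes, then $g^{2s}+\sum g_l^2\in\mathfrak j$ for some $s\geq1$ and $g_l\in\R[[x]]$. If the zero arc were the only such arc, taking $g=|x|^2$ would give $|x|^{4s}\leq C|\nabla f(x)|+O(|x|^{4s+1})$, contrary to our assumption.

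So by Borel's theorem there is a smooth arc $\zeta(u)$, not flat at $0$, with $\zeta(0)=0$ and $\nabla f(\zeta(u))=O(u^\infty)$. It follows that $f(\zeta(u))=O(u^\infty)$.

If $n=1$, then $f$ is flat. For a bump function $\chi\geq0$ and $\epsilon>0$, the amplitude $\chi(\lambda^\epsilon x)$ gives an integral asymptotic to $c\lambda^{-\epsilon}$. This contradicts \eqref{eq:BS} when $(k+1)\epsilon<\gamma$.

Assume now that $d=n-1\geq1$, and order the coordinates so that $\zeta_n$ is not flat. For $z\in\R^d$ and small $u>0$, the map $\Psi(z,u)=\zeta(u)+(z,0)$ is a diffeomorphism onto its image, with Jacobian $|\zeta_n'(u)|$. Each derivative of $\Psi^{-1}$ and of $1/\zeta_n'$ is bounded by a power of $1/u$.

\smallskip\noindent\emph{Step 2: a lower bound on the slices.}
Choose integers $R\geq1$ and $e$ with
\[ \gamma_1:=\gamma-\frac k{2R}>\frac d2,\qquad e\geq2R(n+1). \]
Let $a(u)$ be the sum of the terms of degrees $2,\dots,e$ in the Taylor series of $z\mapsto f(\Psi(z,u))$ at $z=0$. It depends smoothly on $u\geq0$, and for small $z$,
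\begin{equation}\label{eq:taylor}
|f(\Psi(z,u))-a(u)(z)|\leq C|z|^{e+1}+O(u^\infty).
\end{equation}
Choose $q=\tau\sum z_j^{2R}$ and a closed ball $A$ about $a(0)$, in the space of such polynomials, so that $q-ia$ is admissible for all $a\in A$. For each monomial $P$ of degree at most $2Rn$, put
\begin{align*}
J_P(a,\lambda)&=\int_{|z|\leq1}P\,e^{-\lambda(q-ia)}dz,\\
S_P(a,\sigma)&=\int_{|z|\leq1}\frac{P\,dz}{(\sigma+q-ia)^n}=\frac1{(n-1)!}\int_0^\infty\lambda^{n-1}e^{-\sigma\lambda}J_P(a,\lambda)\,d\lambda.
\end{align*}
Let $S$ be the vector of real and imaginary parts of the $S_P$. Its components are constructible, and its derivative in $a$ is $O(\sigma^{-n-1})$.

Fix $a\in A$. By Theorem \ref{thm:C}, some monomial $P$ satisfies $J_P(a,\lambda)\sim c\lambda^{-\alpha}(\log\lambda)^j$ with $c\neq0$ and $\alpha\leq d/2$. Its degree is at most $2Rn$, since monomials of higher degree give $O(\lambda^{-n})$. Then $S_P(a,\sigma)\sim c'\sigma^{\alpha-n}|\log\sigma|^j$ with $c'\neq0$. Hence Proposition \ref{prop:uniform} applies with $\kappa=n-d/2$. Let $M_0$ be the constant it provides.

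\smallskip\noindent\emph{Step 3: an upper bound.}
For small $u_0$, take a smooth probability density $\psi$ supported in $|u-u_0|\leq u_0^{M_0}$, with $\|\psi\|_{C^k}\leq Cu_0^{-M_0(k+1)}$. Let $\chi$ be a cutoff function with small support, equal to $1$ near $z=0$. Define an amplitude by
\[ \varphi(\Psi(z,u))=\frac{\psi(u)}{|\zeta_n'(u)|}\,\chi(z)P(z)\,e^{-\lambda q(z)}. \]
Since $\lambda q(z)=q(\lambda^{1/2R}z)$, we have $\|\varphi\|_{C^k}\leq Cu_0^{-M_1}\lambda^{k/2R}$ for $\lambda\geq1$, where $M_1$ depends only on $M_0$, $k$ and $\zeta$.

Apply \eqref{eq:BS} to $\varphi$. By \eqref{eq:taylor}, replacing $f\circ\Psi$ by $a(u)$ changes the integral by at most
\[ C\lambda\int|z|^{e+1}e^{-\lambda q}dz+\lambda\,O(u_0^\infty)\leq C\lambda^{-n}+\lambda\,O(u_0^\infty). \]
Replacing $\chi$ by the indicator function of the unit ball then changes it by $O(e^{-c\lambda})$. Therefore
\[ \Bigl|\int\psi(u)J_P(a(u),\lambda)\,du\Bigr|\leq Cu_0^{-M_1}\lambda^{-\gamma_1}+\lambda\,O(u_0^\infty). \]
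This also holds trivially for $0<\lambda<1$. Since $\gamma_1<n$, integration in $\lambda$ gives
\[ \Bigl|\int\psi(u)S(a(u),\sigma)\,du\Bigr|\leq Cu_0^{-M_1}\sigma^{\gamma_1-n}+\sigma^{-n-1}O(u_0^\infty). \]
Compare this with Proposition \ref{prop:uniform}. For every $M\geq M_0$ we get
\[ u_0^{M_0}\leq Cu_0^{M(\gamma_1-d/2)-M_1}+O(u_0^\infty)\qquad\text{as }u_0\to0. \]
This is false once $M(\gamma_1-d/2)>M_0+M_1$.
\end{proof}

\subsection{Comparison with an admissible polynomial}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Part (1) is Proposition \ref{prop:loj}, and we may assume that $L\geq1$. Put $\epsilon=1/(4L)$, and choose an integer $R$ with $2R\epsilon\geq n+1$. Let $p$ be the Taylor polynomial of $f$ of degree $2R$. Since $2R>L$, we also have $|\nabla p|\geq c|x|^L$ near $0$. Choose $q=\tau\sum x_j^{2R}$ so that $\Phi=q-ip$ is admissible. Its Hessian at $0$ is $-i$ times that of $f$.

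Let $\chi$ be a cutoff function equal to $1$ near $0$, and put $\chi_\lambda(x)=\chi(\lambda^\epsilon x)$. For $\varphi$ supported close to $0$, and for any polynomial $P$, we have
\begin{equation}\label{eq:localize}
\begin{aligned}
I_f(\varphi;\lambda)&=\int e^{i\lambda f}\varphi\chi_\lambda\,dx+O(\lambda^{-\infty}),\\
J_\Phi(P;\lambda)&=\int e^{-\lambda\Phi}P\chi_\lambda\,dx+O(\lambda^{-\infty}).
\end{aligned}
\end{equation}
Indeed, near the origin the gradients of $f$ and $p$ are at least $c\lambda^{-1/4}$ on the support of $1-\chi_\lambda$. The derivatives of order $l$ of $\chi_\lambda$ and of $e^{-\lambda q}$ are $O(\lambda^{\epsilon l})$. So each integration by parts gains a factor $\lambda^{-1/2}$ \cite[Theorem 7.7.1]{Hor83}. Away from the origin, the contribution to $J_\Phi$ is exponentially small.

Write $e^{i\lambda f}=e^{-\lambda\Phi}e^{\lambda w}$ with $w=q+i(f-p)$. On the support of $\chi_\lambda$ we have $|\lambda w|\leq C\lambda^{1-2R\epsilon}\leq C\lambda^{-n}$. Given $M\geq1$, expand $e^{\lambda w}$ to order $M$, and replace each $\varphi w^j$ by a Taylor polynomial $P_j$ of high enough degree. By \eqref{eq:localize},
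\begin{equation}\label{eq:compare}
I_f(\varphi;\lambda)=\sum_{j<M}\frac{\lambda^j}{j!}J_\Phi(P_j;\lambda)+O(\lambda^{-nM}).
\end{equation}
So $I_f(\varphi;\lambda)$ has a complete asymptotic expansion. Its exponents are congruent modulo $\Z$ to exponents of the $J_\Phi(P;\lambda)$, and it contains logarithms only if they do.

For $M=1$, \eqref{eq:compare} reads $I_f(\varphi;\lambda)=J_\Phi(P_0;\lambda)+O(\lambda^{-n})$. Every polynomial occurs as $P_0$ for an amplitude with arbitrarily small support. Since $\alpha(\Phi)\leq n/2<n$, the least exponent occurring in the $I_f(\varphi;\lambda)$ is $\alpha(\Phi)$, and it is attained in every neighborhood of $0$. Thus
\[ \beta(f)=\frac n2-\alpha(\Phi). \]
The assumption $\beta(f)<1/2$ gives $\alpha(\Phi)>(n-1)/2$. Parts (2) and (3) now follow from Theorem \ref{thm:C}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
If $\beta(f)\geq1/2$, then $n/2-1/6$ is not a decay rate. So every neighborhood of $0$ supports an amplitude for which the upper limit is infinite. If $\beta(f)<1/2$, then Theorem \ref{thm:B} applies, with $h\geq3$ because the critical point is degenerate. It gives amplitudes whose integrals have leading exponent
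\[ \frac{n-1}2+\frac1h\leq\frac n2-\frac16. \qedhere \]
\end{proof}

\begin{thebibliography}{AGV88}

\bibitem[Arn73]{Arn73} V. I. Arnold, \emph{Remarks on the stationary phase method and Coxeter numbers}, Russian Math. Surveys 28 (1973), no. 5.

\bibitem[AGV88]{AGV88} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of differentiable maps, Vol. II}, Birkh\"auser, 1988.

\bibitem[Bar04]{Bar04} D. Barlet, \emph{Singularit\'es r\'eelles isol\'ees et d\'eveloppements asymptotiques d'int\'egrales oscillantes}, S\'emin. Congr. 9 (2004).

\bibitem[CM11]{CM11} R. Cluckers and D. J. Miller, \emph{Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. 156 (2011).

\bibitem[CLR00]{CLR00} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).

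\bibitem[DNS05]{DNS05} J. Denef, J. Nicaise and P. Sargos, \emph{Oscillating integrals and Newton polyhedra}, J. Anal. Math. 95 (2005).

\bibitem[DM96]{DM96} L. van den Dries and C. Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996).

\bibitem[Dui74]{Dui74} J. J. Duistermaat, \emph{Oscillatory integrals, Lagrange immersions and unfolding of singularities}, Comm. Pure Appl. Math. 27 (1974).

\bibitem[Gab74]{Gab74} A. M. Gabrielov, \emph{Bifurcations, Dynkin diagrams, and modality of isolated singularities}, Funct. Anal. Appl. 8 (1974).

\bibitem[H\"or83]{Hor83} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[IM11]{IM11} I. A. Ikromov and D. M\"uller, \emph{Uniform estimates for the Fourier transform of surface carried measures in $\R^3$ and an application to Fourier restriction}, J. Fourier Anal. Appl. 17 (2011).

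\bibitem[Jed02]{Jed02} A. Jeddi, \emph{Preuve d'une conjecture de Palamodov}, Topology 41 (2002).

\bibitem[KS25]{KS25} I.-K. Kim and M. Saito, \emph{Subtlety of oscillation indices of oscillatory integrals of real analytic functions}, arXiv:2511.16257.

\bibitem[Laz73]{Laz73} F. Lazzeri, \emph{A theorem on the monodromy of isolated singularities}, Ast\'erisque 7--8 (1973).

\bibitem[LR97]{LR97} J.-M. Lion and J.-P. Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier 47 (1997).

\bibitem[Mal74]{Mal74} B. Malgrange, \emph{Int\'egrales asymptotiques et monodromie}, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974).

\bibitem[Pal86]{Pal86} V. P. Palamodov, \emph{Asymptotic expansions of integrals in complex and real regions}, Math. USSR-Sb. 55 (1986).

\bibitem[Rui93]{Rui93} J. M. Ruiz, \emph{The basic theory of power series}, Vieweg, 1993.

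\bibitem[SS85]{SS85} J. Scherk and J. H. M. Steenbrink, \emph{On the mixed Hodge structure on the cohomology of the Milnor fibre}, Math. Ann. 271 (1985).

\bibitem[Ste77]{Ste77} J. H. M. Steenbrink, \emph{Mixed Hodge structure on the vanishing cohomology}, in Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977.

\bibitem[Var76]{Var76} A. N. Varchenko, \emph{Newton polyhedra and estimation of oscillating integrals}, Funct. Anal. Appl. 10 (1976).

\bibitem[Var82]{Var82} A. N. Varchenko, \emph{Asymptotic Hodge structure in the vanishing cohomology}, Math. USSR-Izv. 18 (1982).

\end{thebibliography}
\end{document}
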